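\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cd}{{\cc^2}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Htr}{H^{\mathrm{tr}}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title[A short proof of the density of homoclinic tangencies]
{A short proof of the density of homoclinic tangencies for dissipative
polynomial automorphisms of $\cd$}
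\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dujardin and Lyubich proved that homoclinic tangencies are dense in the
bifurcation locus of any holomorphic family of moderately dissipative
polynomial automorphisms of $\cd$. We give a short proof, which uses neither
semi-parabolic implosion nor critical points. We show directly that, as long
as no tangency is created, homoclinic points cannot escape to infinity in the
stable and unstable manifolds. The tools are an elementary form of the
Denjoy--Carleman--Ahlfors Theorem and Ahlfors' proof of the Schwarz Lemma.
The argument also extends the theorem to all dissipative families.
\end{abstract}

\maketitle

\section*{Introduction}

A conjecture of Palis predicts that every surface diffeomorphism can be
approximated by one that is hyperbolic or has a homoclinic tangency, that is,
a non-transverse intersection of the stable and unstable manifolds of a
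saddle \cite{PT}. For rational maps of the sphere, tangencies correspond to
preperiodic critical points, and a few lines based on Montel's Theorem show
that these are dense in the bifurcation locus. The counterpart of this fact
for polynomial automorphisms of $\cd$ is a theorem of R.~Dujardin and
M.~Lyubich \cite{DL}, with a much longer proof. Our purpose is to give a
short one.

Let $(f_\la)_{\la\in\La}$ be a holomorphic family of polynomial automorphisms
of $\cd$ of dynamical degree $d\geq2$, over a connected complex manifold
$\La$. Let $J^*_\la$ be the closure of the set of saddle periodic points of
$f_\la$. The family is \emph{weakly stable} over an open set $V$ if for all
$\mu\in V$ and $x\in J^*_\mu$ there is a holomorphic map $\gamma:V\to\cd$ with
\[
\gamma(\mu)=x\quad\text{and}\quad \gamma(\la)\in J^*_\la
\ \text{ for all }\la\in V.
\]
The collection of all such maps is invariant under the dynamics, so this says
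exactly that $J^*_\la$ moves under an equivariant branched holomorphic motion
\cite[Def.~4.1]{DL}.\footnote{References to \cite{DL} follow the numbering of
the published version.} A parameter is weakly stable if this holds over one
of its neighborhoods. The remaining parameters form the \emph{bifurcation
locus}. A map is \emph{dissipative} if $\abs{\Jac f}<1$, and \emph{moderately
dissipative} if $\abs{\Jac f}<d^{-2}$.

\begin{thmA}[Dujardin--Lyubich]
If the maps $f_\la$ are moderately dissipative, then every non-empty open
subset of $\La$ contains a weakly stable parameter or a parameter with a
homoclinic tangency.
\end{thmA}

This follows at once from the more precise statement below.

\begin{thmAp}[Dujardin--Lyubich]
If the maps $f_\la$ are moderately dissipative, then the bifurcation locus
has a dense subset consisting of parameters with a homoclinic tangency.
\end{thmAp}

The proof in \cite{DL} has three stages. A theory of weak stability produces
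a semi-parabolic periodic point near any bifurcation. Next, ``critical
points'' are found in its basin. Finally, a theory of semi-parabolic
implosion in arbitrary multiplicity moves a critical point onto a stable
manifold. We know of no other proof. Later refinements, such as the density
of quadratic tangencies \cite{D2}, take the theorem as an input.

There is an obvious shorter route. If no tangency appears, then transverse
homoclinic points can be followed locally. They are dense in $J^*$, so weak
stability follows if they can all be followed over one and the same ball. The
obstacle, pointed out in \cite[Rmk.~4.17]{DL}, is that a homoclinic point
might disappear by going to infinity in $W^s(q)\simeq\cc$ or in
$W^u(q)\simeq\cc$. We show that this does not happen.

Let $K$ be the set of points with bounded two-sided orbit. We call a saddle
$q$ \emph{encircled} if it has a bounded open neighborhood in
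$W^s(q)\simeq\cc$ whose boundary is disjoint from $K$. A \emph{degeneration}
is a homoclinic tangency which is a limit of transverse homoclinic points
(see \S\ref{subs:homoclinic} for the precise definition).

\begin{thmB}
Let $q$ be an encircled saddle of $f_{\la_0}$, and let $B$ be a sufficiently
small ball centered at $\la_0$. If $q$ has no degeneration over $B$, then
every transverse homoclinic point of $q$, at any parameter of $B$, can be
followed holomorphically over the whole of $B$.
\end{thmB}

The assumption on $q$ prevents escape in $W^s(q)$. Let $t$ be the linearizing
coordinate of a homoclinic point in $W^u(q)$. Escape in $W^u(q)$ is excluded
in two steps.
\begin{itemize}
\item[-] Step 1: the point can be followed over a ball of radius about
$\abs{t}^{-A}$, for some constant $A$. Otherwise it would travel far while
the map hardly changes. Its iterates would then trace too many approximate
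asymptotic curves for a single entire function of finite order.
\item[-] Step 2: the set of homoclinic points carries a harmonic function
which grows at least like $(\log\abs t)^2$. This dominates the loss
$A\log\abs t$ of Step~1, and the maximum principle makes the radius
independent of $t$.
\end{itemize}

The Jacobian serves only to find an encircled saddle. In the moderately
dissipative case Wiman's Theorem provides one. Known results on the
connectivity of Julia sets provide one for every dissipative map, which gives
the following extension. To our knowledge it is new.

\begin{thmC}
Theorems A and A$\,'$ hold for all dissipative families.
\end{thmC}

Several ideas are borrowed. The use of Wiman's Theorem, and the idea of
contradicting the Denjoy--Carleman--Ahlfors Theorem by iterating an
asymptotic curve, come from \cite[\S7]{DL}. Entire functions of finite order
were brought into polynomial dynamics by Eremenko and Levin \cite{EL}. The
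verification in \S\ref{subs:converse} that our tangencies lie in the
bifurcation locus adapts arguments of \cite[\S4]{DL}. Step~2 combines the
method of Ahlfors \cite{Ah} with a Phragm\'en--Lindel\"of barrier. Theorem~B
is close in spirit to the theorem of Bergweiler and Eremenko \cite{BE} that
all but finitely many asymptotic values of a meromorphic function of finite
order are limits of critical values. No result of \cite{DL} or \cite{BE} is
assumed.

Section~\ref{sec:prel} contains preliminaries, and \S\ref{sec:functions}
contains the two lemmas in one complex variable behind Steps 1 and~2.
Theorem~B is proved in \S\ref{sec:continuation}, and Theorem~A$'$ in
\S\ref{sec:proof}. Theorem~C is proved in Appendix~\ref{sec:dissipative}. We
write $u\lesssim v$ when $u\leq Cv$ for some constant $C$, and $\dd$ denotes
the unit disk.

\section{Preliminaries}\label{sec:prel}

\subsection{Basics}
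Besides textbook complex analysis and hyperbolic dynamics, we use the
following results. Here $f$ is a polynomial automorphism of $\cd$ of
dynamical degree $d\geq 2$.

\begin{itemize}
\item[(F1)] Over any field, a polynomial automorphism of the plane is
conjugate to an affine map, an elementary map, or a composition of H\'enon
maps. Our map $f$ is conjugate to a composition of H\'enon maps which has
degree $d$, as does its inverse. The set $K$ is compact, and it is locally
uniformly bounded in families of compositions of H\'enon maps of fixed
degrees. The map $f^n$ has exactly $d^n$ fixed points, counted with
multiplicity. (See \cite[\S\S2--3]{FM}. The normal form is a formal
consequence of Jung's Theorem, which holds over any field \cite{vdK}.)
\item[(F2)] The map $f$ has infinitely many saddles. For any saddles $p$ and
$q$, possibly equal, $W^s(p)\cap W^u(q)$ is contained in $J^*$, and its
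transverse points are dense in $J^*$ \cite[\S9]{BLS}.
\item[(F3)] (Wiman) If $g$ is a non-constant entire function of order less
than $1/2$, then $\min_{\abs s=r}\abs{g(s)}$ is unbounded as $r\to\infty$
\cite[Chap.~5]{GO}.
\end{itemize}

The sets $K$ and $J^*$ do not change when $f$ is replaced by an iterate.
Hence weak stability does not change either, and any given saddle may be
assumed to be fixed.

\subsection{Families}
The next lemma is immediate from (F1) for families of compositions of H\'enon
maps.

\begin{lem}\label{lem:bounded}
The degree of $f_\la$ is bounded, and the sets $J^*_\la$ are locally
uniformly bounded. In particular, if $\la_n\to\la$, $x_n\in J^*_{\la_n}$ and
$x_n\to x$, then $x\in K_\la$.
\end{lem}

\begin{proof}
The analytic sets $\{\la:\deg f_\la^{\pm1}\leq m\}$ cover $\La$, so one of
them is $\La$. We may thus view the family as a single automorphism over the
field of meromorphic germs at a given parameter. Since $d\geq2$, it is
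conjugate over this field to a composition of H\'enon maps. So near that
parameter, $K_\la$ is locally uniformly bounded outside a proper analytic
subset $\Sigma$. Choose a small coordinate neighborhood $V'\times\Delta$,
with $\Delta$ a disk, such that $\overline{V'}\times\fr\Delta$ avoids
$\Sigma$. The number of fixed points of $f_\la^n$ is constant, so they form a
finite branched cover of the parameter space, and
$\max\set{\norm x: f^n_\la(x)=x}$ is plurisubharmonic in $\la$. By the
maximum principle it is bounded on $V'\times\Delta$ independently of $n$.
This bounds $J^*_\la$. The last assertion follows from the invariance of
$J^*_{\la_n}$.
\end{proof}

\subsection{Homoclinic points}\label{subs:homoclinic}
Let $q$ be a saddle fixed point of $f_{\la_0}$, and let $q_\la$ be its
continuation. For $\la$ near $\la_0$, its multipliers satisfy
\[
\abs{\sigma_\la}<1<a\leq\abs{u_\la}\leq b
\]
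for some constants $a$ and $b$. The manifolds $W^u(q_\la)$ and $W^s(q_\la)$
are parameterized by injective immersions $\psi_\la,\phi_\la:\cc\to\cd$,
which depend holomorphically on $\la$ and satisfy
\[
\psi_\la(0)=\phi_\la(0)=q_\la,\qquad
f_\la(\psi_\la(t))=\psi_\la(u_\la t),\qquad
f_\la(\phi_\la(s))=\phi_\la(\sigma_\la s).
\]
Let $n(t)$ be the least integer $n\geq0$ with $a^n\geq\abs t$. If
$\deg f_\la\leq m$, then $\psi_\la(t)=f_\la^{n}(\psi_\la(u_\la^{-n}t))$ with
$n=n(t)$ gives, uniformly for $\la$ near $\la_0$,
\begin{equation}\label{eq:order}
\log^+\norm{\psi_\la(t)}\lesssim m^{n(t)}\lesssim(1+\abs t)^\rho,
\qquad\rho=\frac{\log m}{\log a}.
\end{equation}

The following observation is from \cite[\S7]{DL}.

\begin{lem}\label{lem:wiman}
Every saddle of a moderately dissipative automorphism is encircled.
\end{lem}

\begin{proof}
After iterating and conjugating, the saddle is fixed and $\deg f^{-1}=d$. We
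have $\abs\sigma<\abs{\Jac f}<d^{-2}$. By \eqref{eq:order} applied to
$f^{-1}$, the coordinates of $\phi$ have order at most
$\log d/\log\abs\sigma^{-1}<1/2$. By (F3), $\phi$ maps some circle
$\set{\abs s=r}$ outside the bounded set $K$.
\end{proof}

Given a small ball $B$ centered at $\la_0$, put
\[
H=\set{(\la,t,s)\in B\times\cc\times\cc:\ \psi_\la(t)=\phi_\la(s)}.
\]
Let $\Htr\subset H$ be the relatively open subset where $\psi_\la'(t)$ and
$\phi_\la'(s)$ are linearly independent. By the Implicit Function Theorem,
the projection $\pi:\Htr\to B$ is a local biholomorphism. A
\emph{degeneration} of $q$ over $B$ is a point of $H\setminus\Htr$ lying in
the closure of $\Htr$. The dynamics acts on $H$ and on $\Htr$ by
$(\la,t,s)\mapsto(\la,u_\la t,\sigma_\la s)$.

\section{Two lemmas in one complex variable}\label{sec:functions}

\subsection{Approximate asymptotic curves}
For $N\geq2$, the set $\set{w:\abs{w^N-1}<1/3}$ has $N$ components
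$\Omega_1,\dots,\Omega_N$, where $\Omega_j$ contains $e^{2\pi ij/N}$. They
are separated by the rays on which $w^N\leq0$. The following is a crude
finite form of the Lindel\"of and Denjoy--Carleman--Ahlfors Theorems. We do
not need the sharp exponent, so a classical area argument is enough.

\begin{lem}\label{lem:DCA}
Let $F$ be an entire function, $r>0$, and $L\geq1$ an integer. Suppose that
for each $j=1,\dots,N$ some path in $F^{-1}(\Omega_j)$ joins the two boundary
circles of the annulus $\set{re^{-L}\leq\abs t\leq re^L}$. Then the maximum
of $v=\log^+\left(3\abs{F^N-1}\right)$ on this annulus is at least $(N/8)^L$.
\end{lem}

\begin{proof}
In the coordinate $\zeta=\log(t/r)\in\cc/2\pi i\zz$, the annulus is
$\set{\abs{\Re\zeta}\leq L}$. The sets $F^{-1}(\Omega_j)$ are open and
disjoint, so we may take the paths to be disjoint simple crosscuts. They
divide the annulus into $N$ channels $C_1,\dots,C_N$. Let $v_j$ be equal to
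$v$ on $C_j$ and to $0$ elsewhere. Since $v$ vanishes near the crosscuts,
$v_j$ is continuous and subharmonic. For $0\leq k\leq L$ put
\[
M_j(k)=\max_{\abs{\Re\zeta}\leq k}v_j .
\]
Each channel contains an arc of the circle $\set{\Re\zeta=0}$ joining two
different crosscuts. At some point of this arc $F^N\leq0$, so
$M_j(0)\geq\log3>1$.

Let $k<L$. By the maximum principle, $M_j(k)$ is attained at a point with
$\abs{\Re\zeta}=k$. The mean value inequality on the unit disk about this
point gives
\[
M_j(k)\leq\alpha_jM_j(k+1),\qquad
\alpha_j=\frac1\pi\operatorname{area}
\big(C_j\cap\set{k-1\leq\abs{\Re\zeta}\leq k+1}\big).
\]
The channels are disjoint, so $\sum\alpha_j\leq8$, and hence
$\prod\alpha_j\leq(8/N)^N$. Multiplying over $j$ and over $k=0,\dots,L-1$, we
obtain $\prod_jM_j(L)\geq(N/8)^{NL}$.
\end{proof}

\subsection{A covering criterion}
Let $Y$ be a connected Riemann surface and $\pi:Y\to\dd$ a local
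biholomorphism. For $y\in Y$, let $\delta(y)$ be the radius of the largest
disk in $\dd$, centered at $\pi(y)$, to which the branch of $\pi^{-1}$
through $y$ extends.

\begin{lem}\label{lem:covering}
Suppose that there is a harmonic function $h\geq0$ on $Y$ such that
\begin{itemize}
\item[(i)] the map $(\pi,h):Y\to\dd\times[0,\infty)$ is proper;
\item[(ii)] for each $r<1$ there is $C_r$ with
$\log(1/\delta)\leq C_r(1+\sqrt h)$ on $Y_r=\set{\abs\pi<r}$.
\end{itemize}
Then $\pi$ is a biholomorphism.
\end{lem}

\begin{proof}
The surface $Y$ is hyperbolic, since $\pi$ is bounded. Write its Poincar\'e
metric of curvature $-4$ as $e^w\abs{d\pi}$. Then $\Delta w=4e^{2w}$ in the
local coordinate $\pi$. The Schwarz Lemma, applied to the branches of
$\pi^{-1}$, gives $w\leq\log(1/\delta)$. The function
\[
w_r=\log\frac r{r^2-\abs\pi^2}\geq0
\]
satisfies the same equation on $Y_r$.

Take $\e>0$ and $r<1$ with $Y_r\neq\emptyset$, and let $\Phi=w-w_r-\e h$ on
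$Y_r$. By (ii), $w-\e h$ is bounded above and tends to $-\infty$ as
$h\to\infty$. Also $w_r\to+\infty$ as $\abs\pi\to r$. So by (i), $\Phi$
attains its maximum. At a maximum point we have
$0\geq\Delta\Phi=4(e^{2w}-e^{2w_r})$, whence $w\leq w_r$ and $\Phi\leq0$.
Therefore $\Phi\leq0$ everywhere.

Letting $\e\to0$ and then $r\to1$, we get $w\leq w_1$ on $Y$. This is the
case of equality in the Schwarz--Pick Lemma for $\pi$. Hence $\pi$ is a
covering of $\dd$, and so a biholomorphism.
\end{proof}

\section{Continuation of homoclinic points}\label{sec:continuation}

In this section we prove Theorem~B. We keep the notation of
\S\ref{subs:homoclinic}, and use local coordinates on $\La$ in which
$\la_0=0$. The exponent $\rho$ in \eqref{eq:order} is fixed once and for all.
Each statement below holds as soon as the ball $B$ is small enough.

\subsection{A fundamental domain}\label{subs:domain}
Since $q$ is encircled, there is a bounded open set $D\ni0$ with
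$\phi_0(\fr D)\cap K_0=\emptyset$. Replacing $D$ by
$\bigcup_{n\geq0}\sigma_0^nD$, which is a finite union, we may assume that
$\sigma_0D\subset D$. Choose a linear form $\ell$ on $\cd$ with
$(\ell\circ\phi_0)'(0)\neq0$. Replacing $D$ by some $\sigma_0^nD$, we may
assume that $\ell\circ\phi_0$ is univalent on a disk containing
$\overline D$.

By Lemma~\ref{lem:bounded}, $\phi_\la(\fr D)\cap J^*_\la=\emptyset$ for
$\la\in B$. By (F2) and invariance,
\begin{equation}\label{eq:wall}
s\notin\fr D\cup\sigma_\la\fr D\quad\text{for all }(\la,t,s)\in H.
\end{equation}
Hence the set
\[
Z=\set{(\la,t,s)\in\Htr:\ s\in D\setminus\sigma_\la D}
\]
is open and closed in $\Htr$. Every point of $\Htr$ with $s\neq0$ has an
iterate in $Z$: take the least $n\in\zz$ with $\sigma_\la^ns\in D$.

Fix an integer
\begin{equation}\label{eq:N}
N>8e^{4\rho}.
\end{equation}
A single polynomial distinguishes the first $N$ iterates of $Z$ from one
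another.

\begin{lem}\label{lem:labels}
There are a polynomial $Q$ on $\cd$ and $\eta\in(0,1)$ such that, for
$(\la,t,s)\in Z$ and $1\leq j\leq N$, $Q$ maps the ball of radius $\eta$
about $\psi_\la(u_\la^jt)$ into $\Omega_j$.
\end{lem}

\begin{proof}
Let $X=\phi_0^{-1}(K_0)$ and $E=X\cap(D\setminus\sigma_0D)$. The sets
$\sigma_0^jE$, $1\leq j\leq N$, are disjoint, compact, and relatively open in
$X$. Their union $E'$ has connected complement. Indeed, let $U$ be a bounded
component of $\cc\setminus E'$. The maximum principle for the maps
$f_0^n\circ\phi_0$, $n\in\zz$, gives $\overline U\subset X$. Since
$\overline U$ is connected and meets $E'$, it lies in $E'$, which is absurd.

The image of $E'$ under the univalent map $\ell\circ\phi_0$ also has
connected complement. By Runge's Theorem, some polynomial $P$ maps
$\ell\circ\phi_0(\sigma_0^jE)$ into $\Omega_j$ for each $j$. Put
$Q=P\circ\ell$, and choose $\eta$ so that $Q$ maps the $2\eta$-neighborhood
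of $\phi_0(\sigma_0^jE)$ into $\Omega_j$.

On $Z$ we have $\psi_\la(u_\la^jt)=\phi_\la(\sigma_\la^js)$. By
Lemma~\ref{lem:bounded}, the coordinate $s$ can accumulate only on $E$ as
$\la\to0$. So for small $B$ this point is within $\eta$ of
$\phi_0(\sigma_0^jE)$.
\end{proof}

\subsection{Step 1: a polynomial bound}
We first compare the parameterizations at nearby parameters. Along bounded
orbits the loss is only polynomial in $t$.

\begin{lem}\label{lem:freeze}
There is a constant $A_0$ with the following property. Let $\la,\mu\in B$ and
$\psi_\la(t)\in J^*_\la$. Then
\[
\norm{\psi_\mu(t)-\psi_\la(t)}\leq(2+\abs t)^{A_0}\norm{\mu-\la},
\]
provided that the right-hand side is at most $1$.
\end{lem}

\begin{proof}
Let $n=n(t)$, and for $0\leq k\leq n$ put
$e_k=\norm{\psi_\mu(u_\mu^{k-n}t)-\psi_\la(u_\la^{k-n}t)}$. The holomorphic
map $\nu\mapsto\psi_\nu(u_\nu^{-n}t)$ is bounded on a fixed neighborhood of
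$\overline B$, independently of $t$. So $e_0\leq C\norm{\mu-\la}$ by the
Cauchy estimates. The points $\psi_\la(u_\la^{k-n}t)$ form an orbit in
$J^*_\la$, so they are uniformly bounded. Hence, for a uniform $C\geq1$,
\[
e_{k+1}\leq C\left(e_k+\norm{\mu-\la}\right)\quad\text{whenever }e_k\leq1.
\]
Choose $A_0$ such that $(2C)^{n(t)+1}\leq(2+\abs t)^{A_0}$ for all $t$. By
induction, $e_k\leq(2C)^{k+1}\norm{\mu-\la}\leq1$ for all $k\leq n$. The case
$k=n$ is the lemma.
\end{proof}

\begin{prop}\label{prop:polynomial}
There are positive integers $A$ and $L_0$ with the following property. Let
$L\geq L_0$ be an integer, and let $(\la(\tau),t(\tau),s(\tau))$ be a path in
$Z$ such that $\abs{t(0)}\leq e^L$ and
$\norm{\la(\tau)-\la(0)}\leq e^{-AL}$ for all $\tau$. Then
$\abs{t(\tau)}<e^{4L}$ for all $\tau$.
\end{prop}

\begin{proof}
Take $A\geq5A_0+1$, and take $L_0$ so large that $b^N\leq e^L$ and
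$(2+e^{5L})^{A_0}e^{-AL}<\eta$ for $L\geq L_0$. Suppose that $\abs{t(\tau)}$
reaches $e^{4L}$, and stop the path the first time it does. For
$1\leq j\leq N$, the path
\[
t_j(\tau)=u_{\la(\tau)}^j\,t(\tau)
\]
starts in $\set{\abs t\leq e^{2L}}$, ends in $\set{\abs t\geq e^{4L}}$, and
stays in $\set{\abs t\leq e^{5L}}$.

Put $\mu=\la(0)$. The point $\psi_{\la(\tau)}(t_j(\tau))$ is homoclinic, so
it belongs to $J^*_{\la(\tau)}$. By Lemma~\ref{lem:freeze}, its distance to
$\psi_\mu(t_j(\tau))$ is less than $\eta$. By Lemma~\ref{lem:labels}, the
entire function $F=Q\circ\psi_\mu$ therefore maps the path $t_j$ into
$\Omega_j$. Lemma~\ref{lem:DCA} with $r=e^{3L}$, together with
\eqref{eq:order}, gives
\[
(N/8)^L\leq\max_{\abs t\leq e^{4L}}\log^+\left(3\abs{F^N-1}\right)
\leq Ce^{4\rho L},
\]
where $C$ depends neither on $L$ nor on the path. By \eqref{eq:N}, this is
impossible if $L_0$ is large enough.
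\end{proof}

\subsection{Step 2: a uniform bound}
Homoclinic points avoid a geometric progression of disks in the unstable
manifold. We obtain the barrier $h$ by placing a zero in each of them.

\begin{lem}\label{lem:barrier}
There are a pluriharmonic function $h$ on $Z$ and a constant $c>0$ such that
$h\geq c(\log^+\abs t)^2$.
\end{lem}

\begin{proof}
By Liouville's Theorem there is $t_0\neq0$ with $\psi_0(t_0)\notin K_0$. By
Lemma~\ref{lem:bounded}, there is $\kappa>0$ such that
$\psi_\la(t)\notin J^*_\la$ when $\la\in B$ and $\abs{1-t/t_0}<\kappa$. Put
$\xi_n=t/(u_\la^nt_0)$. By invariance, $\abs{1-\xi_n}\geq\kappa$ on $Z$ for
all $n$. So the holomorphic function
\[
\Theta(\la,t)=\prod_{n\geq0}(1-\xi_n)
\]
does not vanish on $Z$. There is $C=C(\kappa)$ such that
\[
\log\abs{1-\xi}\geq\log^+\abs\xi-C\min(1,\abs\xi)
\quad\text{whenever }\abs{1-\xi}\geq\kappa,
\]
as one sees by treating $\abs\xi\leq1/2$, $1/2\leq\abs\xi\leq2$ and
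$\abs\xi\geq2$ separately. Summing over $n$ and using
$a\leq\abs{u_\la}\leq b$, we get
\[
\log\abs\Theta\geq\frac{(\log^+\abs{t/t_0})^2}{2\log b}
-C'\left(1+\log^+\abs t\right)\quad\text{on }Z.
\]
Take $h=\log\abs\Theta+C''$ with $C''$ large.
\end{proof}

\begin{proof}[Proof of Theorem B]
Since there is no degeneration, $\Htr$ is closed in $H$. So $Z$ is closed in
$B\times\cd$. As $s$ is bounded on $Z$, the map $(\la,t):Z\to B\times\cc$ is
proper. Recall also that $\pi:Z\to B$ is a local biholomorphism. We use two
standard consequences. First, a segment in $B$ lifts to $Z$ from a given
initial point, provided that $t$ stays bounded along its partial lifts.
Second, if all segments issuing from $\pi(z)$ in a convex open set lift from
$z$, then the lifts form a holomorphic section over that set.

Let $z=(\la,t,s)\in Z$ and $L=\max(L_0,\lceil\log^+\abs t\rceil)$. By
Proposition~\ref{prop:polynomial}, $z$ lies on a section over
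$\set{\mu\in B:\norm{\mu-\la}<e^{-AL}}$.

Now intersect $B$ with any complex line that meets it, and identify the
resulting disk with $\dd$ by an affine map. Let $Y$ be a component of the
preimage of this disk in $Z$. By the previous paragraph and
Lemma~\ref{lem:barrier}, on each $Y_r$ we have
\[
\log(1/\delta)\lesssim1+\log^+\abs t\lesssim1+\sqrt h .
\]
Moreover $(\pi,h)$ is proper on $Y$, because a bound on $h$ gives a bound on
$t$. By Lemma~\ref{lem:covering}, $\pi:Y\to\dd$ is a biholomorphism.

Thus every segment in $B$ lifts from every initial point, and so every point
of $Z$ lies on a section over $B$. By iteration, every point of $\Htr$ with
$s\neq0$ lies on a section of $\Htr$ over $B$. The points with $s=0$ form the
section $(\la,0,0)$.
\end{proof}

\section{Proof of the main theorem on homoclinic tangencies}\label{sec:proof}

Let $q$ be an encircled saddle of $f_{\la_0}$, and let $B$ be a small ball as
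in \S\ref{sec:continuation}.

\subsection{From bifurcations to tangencies}

\begin{prop}\label{prop:stable}
If $q$ has no degeneration over $B$, then the family is weakly stable over
$B$.
\end{prop}

\begin{proof}
Let $\mu\in B$ and $x\in J^*_\mu$. By (F2), $x$ is a limit of transverse
intersection points $x_n$ of $W^s(q_\mu)$ and $W^u(q_\mu)$. By Theorem~B and
(F2), there are holomorphic maps $\gamma_n:B\to\cd$ with $\gamma_n(\mu)=x_n$
and $\gamma_n(\la)\in J^*_\la$ for all $\la$. They form a normal family by
Lemma~\ref{lem:bounded}. Any limit $\gamma$ satisfies $\gamma(\mu)=x$ and
$\gamma(\la)\in J^*_\la$ for all $\la$.
\end{proof}

With Lemma~\ref{lem:wiman}, this shows that in a moderately dissipative
family every bifurcation parameter is a limit of parameters with homoclinic
tangencies. In particular Theorem~A is proved.

\subsection{From tangencies to bifurcations}\label{subs:converse}
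It remains to check that these parameters themselves belong to the
bifurcation locus. The argument is adapted from
\cite[Lemma~4.10 and Prop.~4.14]{DL}.

\begin{prop}\label{prop:converse}
If $z=(\la_1,t_1,s_1)$ is a degeneration of $q$ over $B$, then $\la_1$ is not
weakly stable.
\end{prop}

\begin{proof}
Note that $t_1\neq0$. After iterating, we may assume that $s_1\in D$. The
point $z$ is isolated in the fiber of $H$ over $\la_1$. Otherwise this fiber
would contain an irreducible curve through $z$, on which $s\in D$ by
\eqref{eq:wall}. The function $t$ would be proper on this curve, hence
surjective, and $\psi_{\la_1}$ would be bounded.

So $z$ is an isolated intersection, of multiplicity at least $2$. Choose a
bidisk $W\subset\set{t\neq0}$ about $(t_1,s_1)$ and a ball $V\subset B$ about
$\la_1$, such that $H$ avoids $V\times\fr W$ and meets $\set{\la_1}\times W$
only at $z$. Let $p\neq q$ be another saddle. After shrinking $V$ and passing
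to an iterate, $p$ is fixed and persists as a saddle over $V$.

Suppose that $\la_1$ is weakly stable. We may then assume that the family is
weakly stable over $V$. The set $\mathcal G$ of holomorphic maps
$\gamma:V\to\cd$ with $\gamma(\la)\in J^*_\la$ for all $\la$ is compact and
invariant. If $\gamma\in\mathcal G$ and $\gamma(\mu)=p_\mu$ for some $\mu$,
then $\gamma\equiv p$. Indeed, by equicontinuity, for $\la$ near $\mu$ the
full orbit of $\gamma(\la)$ stays near the saddle $p_\la$, which forces
$\gamma(\la)=p_\la$.

Consequently, if $\gamma(\mu)\in W^s(p_\mu)$ for some $\mu$, then $p$ is the
only cluster value in $\mathcal G$ of the forward iterates of $\gamma$. These
iterates converge locally uniformly to $p$. So $\gamma(\la)\in W^s(p_\la)$
for all $\la$, and its linearizing coordinate is holomorphic in $\la$. The
same applies to $W^s(q)$ and $W^u(q)$. In particular, by (F2), every point of
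$H$ over $V$ lies on a holomorphic section of $H$ over $V$.

Since $z$ is a degeneration, some fiber of $H\cap(V\times W)$ contains a
point of multiplicity $1$. The total multiplicity is constant and at least
$2$, so this fiber contains a second point. Sections through these two points
remain in $V\times W$, so both pass through $z$. Their $t$-coordinates $t'$
and $t''$ satisfy $t'(\la_1)=t''(\la_1)=t_1$. Also $t'\not\equiv t''$,
because $(\la,t)$ determines $s$.

At $\la_1$, the manifold $W^s(p)$ crosses $W^u(q)$ transversally by (F2). By
the Inclination Lemma, it contains disks converging to a disk of $W^s(q)$
about $\psi_{\la_1}(t_1)$. Isolated intersections of complex curves persist,
so there are $\tau_n\to t_1$ with $\psi_{\la_1}(\tau_n)\in W^s(p_{\la_1})$.
By the above, $\tau_n$ extends to a holomorphic function on $V$ with
$\psi_\la(\tau_n(\la))\in W^s(p_\la)$. Since $W^s(p_\la)$ and $W^s(q_\la)$
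are disjoint, the holomorphic functions $\tau_n/t'$ omit $0$ and $1$. They
tend to $1$ at $\la_1$, so by the theorems of Montel and Hurwitz they tend to
$1$ on $V$. The same holds for $\tau_n/t''$. Hence $t'\equiv t''$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A$\,'$]
Let $\la_0$ belong to the bifurcation locus. By Lemma~\ref{lem:wiman},
$f_{\la_0}$ has an encircled saddle $q$. By Proposition~\ref{prop:stable},
$q$ has degenerations at parameters $\la_1$ arbitrarily close to $\la_0$.
Each such $f_{\la_1}$ has a homoclinic tangency, and $\la_1$ belongs to the
bifurcation locus by Proposition~\ref{prop:converse}.
\end{proof}

\appendix
\section{Dissipative families}\label{sec:dissipative}

Moderate dissipativity was used only in Lemma~\ref{lem:wiman}. So Theorem~C
follows from the next statement.

\begin{prop}
Every dissipative polynomial automorphism of $\cd$ of dynamical degree
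$d\geq2$ has an encircled saddle.
\end{prop}

We need two more known results. Let $K^-$ be the set of points with bounded
backward orbit, and let $p$ be a saddle. Note that
$W^s(p)\cap K^-=W^s(p)\cap K$.
\begin{itemize}
\item[(F4)] If $f$ is dissipative, then no component of
$W^s(p)\setminus K^-$ is simply connected \cite[Thm.~0.1 and Cor.~7.4]{BS}.
\item[(F5)] A holomorphic disk which meets $K^-$, and whose boundary does
not, has a transverse intersection with $W^u(p)$. This is shown, for
$f^{-1}$, in \cite[proof of Prop.~1.7]{D1}, by the method of
\cite[\S9]{BLS}.
\end{itemize}

\begin{proof}
Take a saddle $p$, which we may assume to be fixed. The set
$W^s(p)\setminus K$ is non-empty by Liouville's Theorem. By (F4), there is a
Jordan domain $U\subset W^s(p)$ with $U\cap K\neq\emptyset$ and
$\fr U\cap K=\emptyset$. By (F5), $U$ meets $W^u(p)$ transversally at some
point $x$. If $x=p$, then $p$ is encircled.

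Otherwise, by the Birkhoff--Smale Theorem, $x$ belongs to a compact
hyperbolic set in which saddles are dense. The local stable manifolds
$W^s_\e$ vary continuously on this set. Replacing $U$ and $x$ by forward
images, we may assume that $\overline U\subset W^s_{\e/2}(x)$. Let $q$ be a
saddle of the hyperbolic set which is close enough to $x$. Then $W^s_\e(q)$
contains a Jordan domain about $q$ whose boundary is close to $\fr U$. Since
$K$ is closed, this boundary is disjoint from $K$. Thus $q$ is encircled.
\end{proof}

\end{document}
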